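\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[height=22cm, width=15.7cm, hmarginratio={1:1}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\p}{\partial}

\title[Matrix resolvents and spin superdiffusion]{Superdiffusion in the Ablowitz--Ladik spin chain: a proof of the dynamical exponent $3/2$}
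\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The focusing Ablowitz--Ladik lattice is gauge equivalent to the integrable classical Heisenberg chain of Ishimori. We prove that spin transport in this chain at infinite temperature has the Kardar--Parisi--Zhang dynamical exponent $3/2$. In particular, the spin transferred through a bond in time $t$ has size $t^{1/3}$ in every $L^p$, with matching upper and lower bounds. The proof uses matrix resolvents at complex values of the spectral parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Ablowitz--Ladik (AL) lattice \cite{AL} is an integrable discretization of the nonlinear Schr\"odinger equation. Ishimori \cite{I} found that its focusing form is gauge equivalent to the following chain of unit vectors $S_n\in\RR^3$, also called the lattice Landau--Lifshitz model \cite{FT}:
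\beq\label{chain}
\frac{dS_n}{dt}=j_n-j_{n-1},\qquad j_n:=\frac{S_n\times S_{n+1}}{1+S_n\cdot S_{n+1}},\qquad n\in\ZZ .
\eeq
A well-known conjecture says that in isotropic integrable chains at equilibrium, magnetization spreads in time $t$ over a distance $t^{1/z}$ with $z=3/2$. This is the exponent of the Kardar--Parisi--Zhang (KPZ) class. It was found numerically for the quantum Heisenberg chain \cite{Z,LZP} and for~\eqref{chain} \cite{PZ,DKSD}, and it has been observed in experiments \cite{Sch,Wei}. Generalized hydrodynamics predicts that the diffusion constant is infinite \cite{IDMP}, and a kinetic argument involving large slow solitons predicts the value of $z$ \cite{GV}. Bounds on superdiffusive exponents under clustering assumptions are derived in \cite{D}. We refer to \cite{BGI} for a survey.

KPZ exponents are theorems for several stochastic models, such as last passage percolation \cite{J} and the exclusion process \cite{BS}. For the chain~\eqref{chain}, the dynamics in Gibbs states was constructed in \cite{AKV}. For the Toda lattice, the ballistic motion of solitons in equilibrium was established in \cite{Ag}. To our knowledge, the exponent $3/2$ has not been proved for any isotropic spin chain, classical or quantum. We prove it here for~\eqref{chain} at infinite temperature.

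Our starting point is the work of Cafasso and Yang \cite{CY}, who expressed the conserved densities, the currents and the tau-structure of the AL hierarchy through matrix resolvents. Their resolvents are formal series in the spectral parameter. For random data we replace them by actual functions of this parameter, to which potential theory applies.

\begin{defi}
An \emph{equilibrium solution} is a random $C^1$ solution $(S_n(t))_{n\in\ZZ,\,t\in\RR}$ of~\eqref{chain}, with $S_n\neq-S_{n+1}$ throughout, whose law is invariant under translations of $n$ and $t$, and whose spins at any fixed time are independent and uniform on the sphere.
\end{defi}

\begin{lemma}\label{exist}
The periodic chains of length $N\geq5$ with independent uniform initial spins form a tight family. Every limit point as $N\to\infty$ is an equilibrium solution.
\end{lemma}

All results below hold for every equilibrium solution, with the same constants. For $v\in\RR^3$ put $\hat v=-i\,v\cdot\sigma$, where $\sigma$ is the vector of Pauli matrices. The Lax pair of~\eqref{chain} is
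\beq\label{lax}
L_n(\lambda)=1+\lambda\hat S_n,\qquad V_n(\lambda)=\frac{\lambda\hat j_n-\lambda^2\hat A_n}{1+\lambda^2},\qquad A_n:=\frac{S_n+S_{n+1}}{1+S_n\cdot S_{n+1}} .
\eeq
Let $M_n(t,\lambda)\in SL_2(\CC)$ solve $\p_tM_n=V_nM_n$ with $M_n(0,\lambda)=1$. Then
\beq\label{zc}
L_n(t)\,M_{n-1}(t)=M_n(t)\,L_n(0).
\eeq
We take $\lambda=x+iy$ in the punctured upper half-plane $\HH^*=\HH\setminus\{i\}$, and write
\[
w=\frac{1+i\lambda}{1-i\lambda},\qquad \kappa=|w|=e^{-d}\in(0,1),\qquad \tilde L_n=|\det L_n|^{-1/2}L_n .
\]
To compare with \cite{CY}, choose $G_n\in SU(2)$ with $G_n^{-1}(S_n\cdot\sigma)G_n={\rm diag}(-1,1)$, such that $G_{n+1}^{-1}G_n$ has positive diagonal entries. Then $G_{n+1}^{-1}L_nG_n$ is a scalar multiple of the AL Lax matrix
\[
\begin{pmatrix} w& r_n\\ wq_n&1\end{pmatrix},\qquad q_n=-\bar r_n,\quad |r_n|=|j_n| .
\]
Accordingly, a \emph{matrix resolvent} is a sequence of $2\times2$ matrices satisfying $R_nL_n=L_nR_{n-1}$.

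\begin{lemma}\label{res}
For $\lambda\in\HH^*$ and $t\in\RR$ there is, almost surely, a matrix resolvent $R_n(t,\lambda)$ with $\tr\,R_n=1$ and $\det R_n=0$ which has the following properties.
\begin{enumerate}
\item The range of $R_n$ is a function of $(S_l(t))_{l\leq n}$, and its kernel is a function of $(S_l(t))_{l>n}$. Both are uniform on $\CC P^1$, and $\log\|R_n\|$ is exponentially distributed with mean $1/2$.
\item $R_n(t)\,M_n(t)=M_n(t)\,R_n(0)$.
\end{enumerate}
\end{lemma}

This is the analytic counterpart of the basic resolvent $R_-$ of \cite{CY}. Let $\psi_n(t,\lambda)$ be a unit vector in its range, and define
\[
h_n(t,\lambda):=\log|\tilde L_n(t)\,\psi_{n-1}(t)|,\qquad b_n(t,\lambda):=\log|M_n(t)\,\psi_n(0)| .
\]
By~\eqref{zc} we have $h_n(t)-h_n(0)=b_n(t)-b_{n-1}(t)$. So $h_n$ is a conserved density and $b_n$ is its time-integrated current.

\begin{lemma}\label{means}
Put $\gamma:=\frac12(d\coth d-1)$ and $g:=\p_x\gamma$. Then $\EE\,h_n=\gamma$ and $\EE\,b_n=tg$. Both $\gamma$ and $g$ are annihilated on $\HH^*$ by the operator
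\[
\LL:=\p_x^2+\p_y^2-\frac2{y^2}.
\]
\end{lemma}

Our first theorem bounds the fluctuations of all these currents, uniformly in the spectral parameter. We write $\|\cdot\|_p$ for the $L^p$ norm on the probability space, and set
\[
T(\lambda):=1+t\,y^2|\lambda| .
\]

\begin{theorem}\label{currents}
For every $p\geq1$ there is $C_p$ such that, for all $t\geq1$ and $\lambda\in\HH^*$,
\[
\bigl\|b_n(t,\lambda)-t\,g(\lambda)\bigr\|_p\leq C_p\,\bigl(T(\lambda)/\kappa(\lambda)\bigr)^{5/8}.
\]
\end{theorem}

The spin transferred through a bond, and the magnetization of a block, are
\[
J_n(t):=\int_0^tj_n(s)\,ds,\qquad \Sigma_\ell(t):=S_1(t)+\dots+S_\ell(t).
\]
We can now state our main result.

\begin{theorem}\label{main}
There are positive constants $t_0$, $c_p$, $C_p$ such that, for all $p>0$ and $t\geq t_0$,
\beq\label{main1}
c_p\,t^{p/3}\leq \EE\,|J_n(t)|^p\leq C_p\,t^{p/3}.
\eeq
The upper bound holds for all $t\geq1$. Moreover, there are $c,C>0$ such that, for $t_0\leq t\leq\ell^{3/2}$,
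\beq\label{main2}
c\,\frac{t^{2/3}}{\ell}\leq 1-\frac{\EE\,\bigl[\Sigma_\ell(t)\cdot\Sigma_\ell(0)\bigr]}{\EE\,|\Sigma_\ell(0)|^2}\leq C\,\frac{t^{2/3}}{\ell}.
\eeq
\end{theorem}

By~\eqref{main2}, the magnetization of a block of length $\ell$ is frozen for $t\ll\ell^{3/2}$, and has lost a fixed fraction of its correlation at $t=\ell^{3/2}$. Thus $z=3/2$. The theorem also shows that the $1:2:3$ scaling has nontrivial limits. Define the height function $H_n(t)\in\RR^3$ by $H_0=J_0$ and $H_n-H_{n-1}=S_n$, and interpolate it bilinearly from its values at integer $n$ and $t$.

\begin{cor}\label{scal}
As $\varepsilon\to0$, the fields $(a,t)\mapsto\varepsilon H_{a/\varepsilon^2}(t/\varepsilon^3)$ are tight in $C(\RR^2,\RR^3)$. Every limit $\mathcal H$ has Brownian increments in $a$, and $c|t|^{2/3}\leq\EE|\mathcal H(a,t)-\mathcal H(a,0)|^2\leq C|t|^{2/3}$ for all $t$.
\end{cor}

Here is the idea behind Theorem~\ref{currents}. The logarithm of the norm of the transfer matrix from $(0,0)$ to $(n,t)$ is subharmonic in $\lambda$, and it is close to $|b_0+n\gamma|$. If we choose $n$ so that $b_0+n\gamma$ is slightly positive near a given point, we get $\Delta b_0\geq-n\Delta\gamma\approx2b_0/y^2$ there. A slightly negative choice gives the opposite inequality. Hence $\LL b_0\approx0$ for typical samples, and we invert $\LL$. The inversion tolerates local errors of size $T^\theta$ when $\theta<2/3$, and most of the work goes into getting below this threshold.

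The use of subharmonicity for transfer matrices goes back to \cite{CS,He}. The equation $\LL b_0=0$ is a differential form of the dressing equation of soliton gas theory \cite{EK}; see \cite{KT} for its link with potential theory and \cite{BKI} for Landau--Lifshitz magnets. We assume nothing from that theory. We do not identify the limits in Corollary~\ref{scal}, and we do not treat finite temperature or the quantum chain.

Section~\ref{s2} contains the proofs of Lemmas~\ref{exist}--\ref{means} and two continuity estimates. Theorem~\ref{currents} is proved in Section~\ref{s3}. In Section~\ref{s4} we apply it to spin transport.

\section{Matrix resolvents and the spin chain}\label{s2}

This section constructs the dynamics and the resolvent. We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ if also $B\lesssim A$. The constants may depend on moment exponents and on auxiliary parameters that have been fixed, but never on $t$, $\lambda$ or $n$. All random objects are jointly measurable in $(t,\lambda)$. Identities that hold almost surely at each point may therefore be integrated, by Fubini's theorem.

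Since $\hat u\hat v=-u\cdot v+\widehat{u\times v}$, we have
\[
\hat A_n\hat S_n=\hat S_{n+1}\hat A_n=-1-\hat j_n,\qquad \hat j_n\hat S_n=\hat A_n-\hat S_n,\qquad \hat S_{n+1}\hat j_n=\hat A_n-\hat S_{n+1}.
\]
It follows that
\beq\label{VL}
V_nL_n=\frac{\lambda^3}{1+\lambda^2}L_n+\lambda\hat j_n-\lambda^2\hat S_n,
\eeq
and that $L_nV_{n-1}$ is the same expression with $j_{n-1}$ in place of $j_n$. This proves~\eqref{zc}. Note also that $|j_n|\leq|A_n|$, and that at a fixed time the variables $|A_n|^{-2}=(1+S_n\cdot S_{n+1})/2$ are independent and uniform on $[0,1]$. So $|A_n|$ has finite moments of every order less than $2$.

\begin{proof}[Proof of Lemma~\ref{exist}]
The periodic chain is Hamiltonian for the product of the area forms, with energy $-\sum\log(1+S_n\cdot S_{n+1})$. Each term of the energy is bounded below. Hence the flow is global, and it preserves the uniform measure. From~\eqref{chain},
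\[
\frac{d}{dt}\log(1+S_n\cdot S_{n+1})=(j_{n+1}-j_{n-1})\cdot A_n ,
\]
and the right-hand side is bounded in $L^1$ uniformly in $N$. Thus $\sup_{|s|\leq t}|A_n(s)|$ is tight for each $n$ and $t$. This controls both the velocities of the spins and the denominators in~\eqref{chain}. The Arzel\`a--Ascoli and Prokhorov theorems give tightness. The integrated equations, the invariances and the fixed-time laws pass to the limit.
\end{proof}

We record some linear algebra. Let $R$ be a rank-one projector, with unit vectors $\psi$ and $\psi^+$ spanning its range and its kernel. Then $\|R\|=\|1-R\|=|\det(\psi,\psi^+)|^{-1}$. If $|\det\Phi|=1$, $R'=\Phi R\Phi^{-1}$ and $B=\log|\Phi\psi|$, we obtain
\begin{gather}
\|\Phi R\|=e^{B}\|R\|,\qquad \|\Phi(1-R)\|=|\Phi\psi^+|\,\|R\|=e^{-B}\|R'\|,\label{la1}\\
|B|\leq\log\|\Phi\|\leq|B|+\log\|R\|+\log\|R'\|+1.\label{la2}
\end{gather}

\begin{proof}[Proof of Lemma~\ref{res}]
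Put $P_n=(1+S_n\cdot\sigma)/2$ and $K_n=P_n+w(1-P_n)$. Then $L_n=(1-i\lambda)K_n$, and $\tilde L_n$ equals $\kappa^{-1/2}K_n$ up to a phase. For a fixed unit vector $\psi$, the variable $|P_n\psi|^2$ is uniform on $[0,1]$. Therefore, with $\xi$ uniform on $[-1,1]$,
\beq\label{step}
|\tilde L_n\psi|^2=\cosh d+\xi\sinh d,\qquad \EE\,|\tilde L_n\psi|^{-3}=\frac1{\cosh(d/2)}.
\eeq
Give $\CC P^1$ the metric $\delta(\psi,\psi')=|\det(\psi,\psi')|/(|\psi||\psi'|)$. By~\eqref{step} and the Cauchy--Schwarz inequality,
\[
\EE\,\delta(L_n\psi,L_n\psi')^{3/2}\leq\frac{\delta(\psi,\psi')^{3/2}}{\cosh(d/2)}.
\]
So the line through $L_nL_{n-1}\cdots L_{n-l}\psi$ converges almost surely as $l\to\infty$, and the limit does not depend on $\psi$. It is uniform by rotation invariance. We take it as the range of $R_n$. Since $L_n^{-1}$ is proportional to $1-\lambda\hat S_n$, the line through $L_{n+1}^{-1}\cdots L_{n+l}^{-1}\psi$ converges in the same way, and we take its limit as the kernel. The two lines are independent, so $\|R_n\|^{-2}$ is uniform on $[0,1]$. This proves (1).

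For (2), let $\Phi_l(t)=\tilde L_n(t)\cdots\tilde L_{n-l+1}(t)$. By~\eqref{step} the variables $h_n$ at a fixed time are i.i.d., with mean $\frac12\EE\log(\cosh d+\xi\sinh d)=\gamma>0$. Hence $\Phi_l(t)^{-1}\psi_n(t)\to0$ as $l\to\infty$. Also,
\[
\Phi_l(t)^{-1}M_n(t)\,\psi_n(0)=M_{n-l}(t)\,\Phi_l(0)^{-1}\psi_n(0)\to0
\]
in probability, because the law of $M_{n-l}(t)$ does not depend on $l$. As $|\det\Phi_l|=1$, the vectors $\psi_n(t)$ and $M_n(t)\psi_n(0)$ are parallel. The kernels are treated in the same way.
\end{proof}

At a fixed time, let $\F_n$ be generated by $(S_l)_{l\leq n}$. The variables $\tilde h_n:=h_n-\gamma$ are martingale differences for this filtration, for all $\lambda$ at once. By~\eqref{step},
\beq\label{mom}
\|\tilde h_n\|_p\lesssim\bar\gamma^{1/2},\qquad\text{where}\quad \bar\gamma:=(1-\kappa^2)^2=\frac{16y^2}{|\lambda+i|^4}\asymp\min(1,\gamma).
\eeq

\begin{proof}[Proof of Lemma~\ref{means}]
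We have already seen that $\EE\,h_n=\gamma$. By Lemma~\ref{res}(2),
\beq\label{bint}
b_n(t)=\int_0^t{\rm Re}\,\langle\psi_n(s),V_n(s)\psi_n(s)\rangle\,ds .
\eeq
Averaging over rotations about $S_n$ gives $\EE[j_n|\F_n]=0$ and $\EE[A_n|\F_n]=S_n$. In the notation of~\eqref{step}, $\langle\psi_n,(S_n\cdot\sigma)\psi_n\rangle=\p_d\log(\cosh d+\xi\sinh d)$, which has mean $2\p_d\gamma$. So the integrand in~\eqref{bint} has mean
\beq\label{gform}
{\rm Re}\Bigl(\frac{i\lambda^2}{1+\lambda^2}\Bigr)\,2\p_d\gamma=-\frac{4xy}{|1+\lambda^2|^2}\,\p_d\gamma=\p_xd\;\p_d\gamma=g .
\eeq
On functions of $d$, the hyperbolic Laplacian $y^2\Delta$ acts as $\sinh^2d\;\p_d^2$. Differentiation gives $\sinh^2d\;\p_d^2\gamma=2\gamma$, that is, $\LL\gamma=0$. Finally, $\LL$ commutes with $\p_x$.
\end{proof}

We have $0\leq\p_d\gamma\lesssim1-\kappa^2$ and $|x|\leq\min(|\lambda|,|\lambda-i|)\leq2|\lambda||\lambda-i|$. So~\eqref{gform} gives
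\beq\label{gbound}
t\,|g|\lesssim T/\kappa .
\eeq
The next two lemmas control the dependence on $\lambda$.

\begin{lemma}\label{twopt}
Let $\lambda,\lambda'\in\HH^*$ and $|\lambda-\lambda'|\leq\varrho y$, where $0<\varrho\leq1/2$. Then, for $n>l$,
\[
\EE\bigl[(\tilde h_n(\lambda)-\tilde h_n(\lambda'))^2\,\big|\,\F_l\bigr]\lesssim\bar\gamma\,\bigl(e^{-c\bar\gamma(n-l)}+\varrho^{3/2}\bigr).
\]
\end{lemma}

\begin{proof}
Primes refer to $\lambda'$. We have $\bar\gamma'\asymp\bar\gamma$ and $|w-w'|\lesssim\varrho(1-\kappa^2)$. By~\eqref{mom} we may assume that $\varrho$ is small, and by symmetry that $\kappa\leq\kappa'$. Put $\delta_n=\delta(\psi_n,\psi_n')$. We claim that
\beq\label{drift}
\EE[\delta_n^{3/2}\,|\,\F_l]\lesssim e^{-c\bar\gamma(n-l)}+\varrho^{3/2},\qquad n\geq l .
\eeq
Condition on $\F_{n-1}$, and abbreviate $\psi=\psi_{n-1}$, $K=K_n$, $P=P_n$ and $Q=|K\psi||K'\psi'|$. Then $\delta_n=|\det(K\psi,K'\psi')|/Q$, where
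\begin{align}
\det(K\psi,K'\psi')&=w\det(\psi,\psi')+(w'-w)\det(P\psi,\psi')\label{d1}\\
&=\tfrac12(w+w')\det(\psi,\psi')+\tfrac12(w'-w)\det\bigl((S_n\cdot\sigma)\psi,\psi'\bigr).\label{d2}
\end{align}
By~\eqref{step},
\beq\label{d3}
\EE\,\bigl(\sqrt{\kappa\kappa'}/Q\bigr)^{3/2}\leq\bigl(\cosh(d/2)\cosh(d'/2)\bigr)^{-1/2}.
\eeq

Fix a small $d_0>0$, and suppose first that $d\geq d_0$. After division by $Q$, the last term of~\eqref{d1} is at most $|w-w'|/|P\psi'|$, which is $O(\varrho)$ in $L^{3/2}$. With~\eqref{d3} this gives $\|\delta_n\|_{3/2}\leq(1-c)\delta_{n-1}+C\varrho$, and iteration proves~\eqref{drift}.

Suppose next that $d<d_0$, so that $\bar\gamma\asymp d^2$. Put $\mu=|w+w'|/(2Q)$. Since $|w+w'|^2=4\kappa\kappa'(1+O(d^2\varrho^2))$, formulas \eqref{step} and~\eqref{d3} give
\[
\mu=1+O(d),\qquad \EE\,\mu=1+O(d^2),\qquad \EE\,\mu^{3/2}\leq1-cd^2 .
\]
By~\eqref{d2} and $\EE S_n=0$, we have $\delta_n=|\mu\delta_{n-1}+z|$ for a complex variable $z$ with $|z|\lesssim d\varrho$ and $|\EE z|\lesssim d^2\varrho$. Let $v_n=(\delta_n,\varrho)\in\CC\times\RR$. Then $|v_n|=|\mu v_{n-1}+v|$, where $v=(z,(1-\mu)\varrho)$ satisfies the same two bounds as $z$. As $|v_{n-1}|\geq\varrho$, a second-order Taylor expansion in $v$ and Young's inequality give
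\[
\EE\,|v_n|^{3/2}\leq(1-cd^2)|v_{n-1}|^{3/2}+Cd^2\varrho\,|v_{n-1}|^{1/2}\leq(1-\tfrac c2d^2)|v_{n-1}|^{3/2}+C'd^2\varrho^{3/2}.
\]
Iteration again proves~\eqref{drift}.

Now $\tilde h_n$ is the centered version of $\log|K\psi|$, and $|K\psi|^2=1-(1-\kappa^2)|(1-P)\psi|^2$. For $\kappa\geq1/2$ we get $\bigl|\log|K\psi|-\log|K'\psi'|\bigr|\lesssim\bar\gamma^{1/2}(\delta_{n-1}+\varrho)$. For $\kappa<1/2$, the inequality $\log^2(1+s)\lesssim s^{3/2}$ gives
\[
\bigl|\log|K\psi|-\log|K'\psi'|\bigr|^2\lesssim(\delta_{n-1}+\varrho)^{3/2}\bigl(|P\psi|^{-3/2}+|P\psi'|^{-3/2}\bigr).
\]
In both cases the conditional second moment is $O(\bar\gamma(\delta_{n-1}+\varrho)^{3/2})$, and \eqref{drift} completes the proof.
\end{proof}

From now on we fix $t\geq1$ and write $b=b_0(t,\cdot)$ and $u=b-tg$.

\begin{lemma}\label{pole}
There is a random variable $u(i)$ such that, for all $\lambda\in\HH^*$,
\[
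\EE\,|u(\lambda)|\lesssim t,\qquad \EE\,|u(\lambda)-u(i)|\lesssim t\,\kappa^{1/6}.
\]
\end{lemma}

\begin{proof}
Away from $i$ we have $\|V_0\|\lesssim|A_0|$, so by~\eqref{bint} it suffices to treat small $\kappa$. By~\eqref{VL}, the integrand of~\eqref{bint} equals a deterministic number plus
\[
F(\lambda)={\rm Re}\,\frac{\langle L_0\psi_{-1},(\lambda\hat j_0-\lambda^2\hat S_0)\psi_{-1}\rangle}{|L_0\psi_{-1}|^2}.
\]
Define $F(i)$ by taking $\psi_{-1}$ in the range of $P_{-1}$. Then $|F|\lesssim|A_0|/|P_0\psi_{-1}|$, which is bounded in $L^{3/2}$ because the two factors are independent.

Outside an event of probability at most $2\kappa^{1/2}$, both $|P_{-1}\psi_{-2}(\lambda)|$ and $|P_0\psi_{-1}(\lambda)|$ are at least $\kappa^{1/4}$. In that case $\delta(\psi_{-1}(\lambda),\psi_{-1}(i))\leq\kappa^{3/4}$, and hence $|F(\lambda)-F(i)|\lesssim|A_0|\kappa^{3/4}\kappa^{-1/2}$. H\"older's inequality on the exceptional event gives $\EE|F(\lambda)-F(i)|\lesssim\kappa^{1/6}$. It remains to subtract the means and integrate in time.
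\end{proof}

\section{From matrix resolvents to current fluctuations}\label{s3}

The goal of this section is Theorem~\ref{currents}. We first show that $\LL u$ is small on discs, and then we invert $\LL$. Throughout, $\theta=5/8$.

Fix $\lambda_0\in\HH^*$. Until the end of the proof of Proposition~\ref{local}, the symbols $\kappa$, $T$ and $\gamma_0$ denote the values of $\kappa$, $T$ and $\gamma$ at $\lambda_0$. Put
\[
\rho=\kappa\,{\rm Im}\,\lambda_0/100,\qquad \zeta=(\lambda-\lambda_0)/\rho,\qquad D_a=D_a(\lambda_0)=\{|\zeta|<a\}.
\]
Derivatives, integrals and convolutions are taken in $\zeta$. In this coordinate $\LL$ is replaced by $\Delta-W$, where $W=2\rho^2/y^2\lesssim\kappa^2$; the pairing $\int u\,\LL\varphi$ is unchanged. Each of $y$, $|\lambda|$, $|\lambda\pm i|$ varies by a bounded factor on $D_{20}$. Harnack's inequality, interior elliptic estimates and~\eqref{gbound} give
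\beq\label{ell}
\gamma\asymp\gamma_0\lesssim1+\log(1/\kappa),\qquad\|\gamma\|_{C^2}\lesssim\gamma_0,\qquad\|tg\|_{C^2}\lesssim T/\kappa\qquad\text{on }D_{10}.
\eeq
Let $k$ be a smooth radial probability density supported in the unit disc, and let $k_s=s^{-2}k(\cdot/s)$. Finally, put $I=\int_{D_{10}}|u|$.

\begin{prop}\label{local}
Fix $p\geq1$, $\eta>0$ and a dyadic number $r\leq1$. Let $\varphi\geq0$ be supported in $D_1$, with $\|\varphi\|_{C^2}\leq1$. There is a random variable $Z$ with $\|Z\|_p\leq C(p,\eta,r)$ such that
\begin{align}
|u(\lambda_0)|&\leq CI+Z\,(T/\kappa)^\theta,\label{p1}\\
\int_{D_1}|u-u*k_r|&\leq Cr^2I+Z\,(T/\kappa)^\theta,\label{p2}\\
\Bigl|\int u\,\LL\varphi\Bigr|&\leq\eta\,\kappa I+Z\,\kappa^\beta T^\theta.\label{p3}
\end{align}
Here $C$ and $\beta>0$ depend only on $p$.
\end{prop}

We begin with the transfer matrices. Define $\Phi_0=M_0(t)$ and $\Phi_n=\tilde L_n(t)\Phi_{n-1}$ for $n\in\ZZ$. The function
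\[
f_n:=\log\|\Phi_n\|
\]
is subharmonic on $\HH^*$, since $\log|\det L_n|$ is harmonic there. Moreover,
\[
B_n:=\log|\Phi_n\psi_0(0)|=b+n\gamma+N_n,\qquad\text{where}\quad N_0=0,\quad N_n-N_{n-1}=\tilde h_n(t).
\]
Put $\nu_*=\log\|R_0(0)\|$ and $\nu_n=\log\|R_n(t)\|$. Lemma~\ref{res} and \eqref{la1}--\eqref{la2} give
\beq\label{fB}
|B_n|\leq f_n\leq|B_n|+\nu_*+\nu_n+1,\qquad\bigl|e^{f_n}-e^{B_n+\nu_*}\bigr|\leq e^{\nu_n-B_n}.
\eeq

Fix $0<\epsilon\leq10^{-3}$ and a deterministic number $\Theta\geq T/\kappa$. Constants will not depend on $\Theta$. We say that a statement holds \emph{with high probability} if it fails with probability $O(\Theta^{-q})$ for every $q$. In proving such a statement we may assume that $\Theta$ is large. We work on the event
\[
\A_\Theta=\Bigl\{\sup_{D_8}f_0\leq\Theta\Bigr\},
\]
on which $|b|\leq\Theta$ and $|u|\lesssim\Theta$ in $D_8$.

The function $u$ is rough, so we compare it with $\bar u:=u*k_{s_0}$, where $s_0$ is the largest dyadic number not exceeding $\Theta^{-1/4}$. Let $n_1=\lceil C_1\Theta/\gamma_0\rceil$ with $C_1$ a large constant, and let $N^*=\max_{|n|\leq n_1}|N_n|$. By~\eqref{mom} and the inequalities of Doob and Burkholder, $\|N^*(\zeta)\|_q\lesssim\Theta^{1/2}$ for every $q$. On $\A_\Theta$ we have $n_1\gamma\geq|b|$ in $D_8$, so~\eqref{fB} gives
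\[
|f_{\pm n_1}-(n_1\gamma\pm b)|\leq Y_0:=N^*+\nu_*+\nu_{n_1}+\nu_{-n_1}+1 .
\]
Now use the two submean inequalities $f_{\pm n_1}\leq f_{\pm n_1}*k_{s_0}$. By~\eqref{ell}, convolution with $k_{s_0}$ changes $n_1\gamma$ and $tg$ by $O(\Theta s_0^2)$. We conclude that on $\A_\Theta$, for $\zeta\in D_7$,
\beq\label{smooth}
|u-\bar u|\leq Y:=C\Theta^{1/2}+Y_0+Y_0*k_{s_0},\qquad\text{with}\quad\|Y(\zeta)\|_q\lesssim\Theta^{1/2}.
\eeq

For $\Theta^{-1}\leq s\leq1$, an \emph{$s$-bump} is a nonnegative function $\varphi$, supported in a disc of radius $2s$ inside $D_6$, with $|\nabla^l\varphi|\lesssim s^{-l}$ for $l=0,1,2$. The following lemma is the main step of the proof.

\begin{lemma}\label{comp}
Let $\N=\Theta^{2\epsilon}(\kappa\Theta)^{3/5}$. For each $s$-bump $\varphi$, with high probability the event $\A_\Theta$ implies
\[
\Bigl(\inf_{{\rm supp}\,\varphi}\bar u\Bigr)\int W\varphi-\N\;\leq\;\int u\,\Delta\varphi\;\leq\;\Bigl(\sup_{{\rm supp}\,\varphi}\bar u\Bigr)\int W\varphi+\N .
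\]
\end{lemma}

\begin{proof}
We prove the lower bound first. By a union bound, it suffices to fix an integer $E=O(\Theta)$ and to work on the event
\[
\A'=\A_\Theta\cap\{\bar u\geq E\text{ on }{\rm supp}\,\varphi\}.
\]
Introduce the deterministic quantities
\[
m=\Theta^{1/2+\epsilon},\qquad\omega=(\kappa\Theta)^{-2/5}\leq1,\qquad\ell=\omega\Theta/\gamma_0,\qquad X(\zeta)=\frac{m-E-tg}{\gamma}.
\]
By~\eqref{ell}, $\|X\|_{C^2}\lesssim\ell/\omega$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put
\[
\chi_n=\chi\bigl((X-n)/\ell\bigr),\qquad p_n=\chi_n-\chi_{n+1}.
\]
The weights $p_n(\zeta)$ are nonnegative, have sum $1$, and vanish unless $X-1<n<X+\ell$. For $C_1$ large, all such $n$ satisfy $|n|\leq n_1$. Since $\chi'$ and $\chi''$ have bounded variation, $\sum_n|\Delta(\varphi p_n)|\lesssim\Theta^2$. Subharmonicity gives
\beq\label{key}
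0\leq\sum_n\int f_n\,\Delta(\varphi p_n).
\eeq

\emph{Replacing $f_n$ by $B_n+\nu_*$.} On $\A'$, at points of the support of $\varphi p_n$, we have $B_n\geq m-\gamma-Y-N^*$ by~\eqref{smooth}. Here $\gamma\leq m/4$ for large $\Theta$. If $Y+N^*+\nu_n\leq m/4$, then \eqref{fB} gives $|f_n-B_n-\nu_*|\leq2e^{-m/2}$. The opposite case has probability $O(\Theta^{-q})$ for every $q$, and in that case $|f_n-B_n-\nu_*|\lesssim\Theta+N^*+\nu_*+\nu_n$. Hence the mean of $1_{\A'}|f_n-B_n-\nu_*|$ is $O(\Theta^{-q})$ for every $q$, uniformly on the support. By Markov's inequality, with high probability the replacement changes~\eqref{key} by at most $1$ on $\A'$.

Substitute $B_n=u+tg+n\gamma+N_n$. We have $\Delta g=Wg$, $\Delta\gamma=W\gamma$ and $\sum np_n=X+O(\ell+1)$, so the terms containing $g$ cancel. After a summation by parts in the term containing $N_n$, we obtain
\beq\label{key2}
\int u\,\Delta\varphi\geq E\int W\varphi-C\kappa^2(m+\omega\Theta+\gamma_0)-\int\nu_*\Delta\varphi-\sum_n\Xi_n-1,
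\eeq
where
\[
\Xi_n=\int\tilde h_n\,\Delta F_n,\qquad F_n=\varphi\,(\chi_n-1_{n\leq0}).
\]
The second term on the right of~\eqref{key2} is $O(\Theta^\epsilon(\kappa\Theta)^{3/5})$. The third has bounded moments, because $\int|\Delta\varphi|\lesssim1$. It remains to estimate the sum of the martingale differences $\Xi_n$, of which $O(\Theta/\gamma_0)$ are nonzero.

\emph{The size of $F_n$.} On every horizontal or vertical segment, $X$ has a bounded number of intervals of monotonicity. Indeed, $\gamma^2$ times its derivative is a polynomial in $d$ with rational coefficients, the derivative of $d$ is rational, and all degrees are bounded. Dividing by the leading coefficient and differentiating lowers the degree in $d$, so Rolle's theorem bounds the number of isolated zeros. Integrating along segments, we get
\[
\int_{{\rm supp}\,\varphi}1_{|X-n|\leq\ell}\;\frac{|\nabla X|}{\ell}\lesssim s .
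\]
The integrand dominates $|\nabla\chi_n|$ up to a constant, and $|\nabla^2\chi_n|\lesssim\omega^{-1}(1+1_{|X-n|\leq\ell}|\nabla X|/\ell)$. Therefore
\[
\int|\nabla F_n|\lesssim1,\qquad\int|\Delta F_n|\lesssim\omega^{-1}.
\]

\emph{The martingale estimate.} Write
\[
\Xi_n=\int(\tilde h_n-\tilde h_n*k_\omega)\,\Delta F_n-\int(\tilde h_n*\nabla k_\omega)\cdot\nabla F_n .
\]
Since $\int\nabla k_\omega=0$, this exhibits $\Xi_n$ as the integral of $\tilde h_n(\zeta)-\tilde h_n(\zeta')$ against a deterministic signed measure. That measure has total variation $O(\omega^{-1})$ and is supported on $|\zeta-\zeta'|\leq\omega$. Lemma~\ref{twopt} with $\varrho=\kappa\omega/2$ gives, for every $l$,
\[
\sum_{n>l}\EE[\Xi_n^2\,|\,\F_l]\lesssim\omega^{-2}\bigl(1+\Theta(\kappa\omega)^{3/2}\bigr)\lesssim(\kappa\Theta)^{6/5}.
\]
Let $Q=\sum_n\EE[\Xi_n^2|\F_{n-1}]$ and let $q$ be a positive integer. Expanding $Q^q$ over ordered indices and conditioning successively, we find $\EE\,Q^q\lesssim(\kappa\Theta)^{6q/5}$. The Burkholder--Rosenthal inequality \cite[Theorem~21.1]{Bu} and~\eqref{mom} now give
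\[
\EE\,\Bigl|\sum_n\Xi_n\Bigr|^{2q}\lesssim\EE\,Q^q+\sum_n\EE\,|\Xi_n|^{2q}\lesssim(\kappa\Theta)^{6q/5}+\Theta\,\omega^{-2q}\lesssim\Theta\,(\kappa\Theta)^{6q/5}.
\]
So $|\sum\Xi_n|\leq\Theta^\epsilon(\kappa\Theta)^{3/5}$ with high probability. This proves the lower bound.

For the upper bound, let $\psi^+$ be a unit vector in the kernel of $R_0(0)$, and put $B^+_n=\log|\Phi_n\psi^+|$. The estimates~\eqref{fB} also hold for $B_n^+$. By~\eqref{la1},
\[
B_n^+=(-u+\nu_0-\nu_*)-tg-n\gamma+N_n^+ .
\]
Here $N_n^+$ is built from the kernels of the $R_n(t)$ and the matrices $\tilde L_n(t)^{-1}$ exactly as $N_n$ was built from the ranges and the $\tilde L_n(t)$, with the lattice reversed. In particular \eqref{mom} and Lemma~\ref{twopt} apply to its increments. We repeat the argument with $(n,g,u,\bar u,Y)$ replaced by $(-n,\,-g,\,-u+\nu_0-\nu_*,\,-\bar u,\,Y+\nu_0+\nu_*)$. The additional term $\int(\nu_0-\nu_*)\Delta\varphi$ has bounded moments.
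\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
We first keep $\Theta$ deterministic. In this part of the proof, every statement holds with high probability on $\A_\Theta$. Put $\N'=\Theta^\epsilon\N$.

Let $\Psi$ be the radial function supported in $|\zeta|\leq2$ with $\Delta\Psi=k_2-k_1$. It is radially nonincreasing, hence nonnegative. Its translates and dilates are bumps, and $\Delta[\Psi(\cdot/s)]=k_{2s}-k_s$. Apply Lemma~\ref{comp} to them, for all dyadic $s\in[s_0,1/2]$ and all centers in a $\Theta^{-2}$-net of $D_5$. The functions $u*k_s$ with $s\geq s_0$ have Lipschitz constant $O(\Theta^{5/4})$, so we can pass from the net to all centers. Summing over scales, we get
\beq\label{tele}
|\bar u(\zeta)-u*k_s(\zeta)|\lesssim s^2\sup_{|\zeta'-\zeta|\leq s}|\bar u(\zeta')|+\N'
\eeq
for all $\zeta\in D_5$ and all dyadic $s\in[s_0,1]$.

Let $\Lambda$ be the maximum of $(5-|\zeta|)^2|\bar u(\zeta)|$ on $D_5$. At a point $\zeta$ where it is attained, choose a dyadic $s$ comparable to a small constant times $5-|\zeta|$. Note that $|u*k_s|\lesssim s^{-2}I$. If $s\geq s_0$, then \eqref{tele} gives $\Lambda\leq\Lambda/2+C(I+\N')$. If $s<s_0$, then $|\bar u|\lesssim s_0^{-2}I$ gives $\Lambda\lesssim I$. Consequently
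\beq\label{reg}
\sup_{D_4}|\bar u|\lesssim I+\N',\qquad\sup_{D_3}|\bar u-u*k_s|\lesssim s^2I+\N'\quad(s_0\leq s\leq1,\ s\text{ dyadic}).
\eeq

Now take a dyadic $s\asymp\Theta^{-\epsilon}$. As $|\nabla(u*k_s)|\lesssim s^{-3}I$, the oscillation of $\bar u$ on any disc of radius $2s^5$ in $D_3$ is $O(s^2I+\N')$. Use a partition of unity to write $\varphi$ as a sum of $O(s^{-10})$ bumps of scale $s^5$, and apply Lemma~\ref{comp} to each. This gives
\[
\Bigl|\int u\,\Delta\varphi-\int\bar u\,W\varphi\Bigr|\lesssim\kappa^2s^2I+s^{-10}\N' .
\]
By~\eqref{smooth}, both $|u-\bar u|(\lambda_0)$ and $\int_{D_1}|u-\bar u|$ are at most $\Theta^{1/2+\epsilon}$. Put $\alpha=3/5+13\epsilon$. Once $\Theta$ is so large that $s_0\leq r$, we have shown that
\beq\label{three}
\begin{gathered}
|u(\lambda_0)|\lesssim I+\Theta^\alpha,\qquad\int_{D_1}|u-u*k_r|\lesssim r^2I+\Theta^\alpha,\\
\Bigl|\int u\,\LL\varphi\Bigr|\lesssim\Theta^{-2\epsilon}\kappa I+\kappa^{-13\epsilon}(\kappa\Theta)^\alpha ,
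\end{gathered}
\eeq
with constants independent of $r$ and $\eta$.

We now choose $\Theta$ depending on the sample. Let $\Theta_l=2^lT/\kappa$ for $l\geq0$, and let $\mathcal B_l$ be the exceptional event at level $\Theta_l$. The variable $Z_0=\sum_l\Theta_l1_{\mathcal B_l}$ has bounded moments of all orders. Let $\Theta$ be the first $\Theta_l$ exceeding $Z_0+\sup_{D_8}f_0+C(\eta,r,\epsilon)$, where the last constant is large. Then~\eqref{three} holds for this $\Theta$. By subharmonicity and~\eqref{fB},
\[
\sup_{D_8}f_0\lesssim\int_{D_{10}}f_0\lesssim I+T/\kappa+\int_{D_{10}}(\nu_*+\nu_0).
\]
Thus $\Theta\lesssim T/\kappa+I+Z_1$, where $Z_1$ has bounded moments. Since $\alpha<\theta<1$, Young's inequality gives \eqref{p1} and~\eqref{p2}.

For~\eqref{p3}, put $U=(|\int u\,\LL\varphi|-\eta\kappa I)_+$. Young's inequality gives $\kappa^{-13\epsilon}(\kappa I)^\alpha\leq\eta'\kappa I+C_{\eta'}\kappa^{-39\epsilon}$ for every $\eta'>0$. Hence
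\[
\|U\|_q\lesssim\kappa^{-39\epsilon}T^\alpha\qquad\text{for every }q .
\]
This suffices when $\kappa\geq1/2$. When $\kappa<1/2$ we have $T\asymp t$, and Lemma~\ref{pole} together with $\int\Delta\varphi=0$ gives $\|U\|_1\lesssim\kappa^{1/6}T$. Let $a=\min(1/100,1/(2p))$ and take $\epsilon=a/468$. For a suitable finite $q$, H\"older's inequality gives
\[
\|U\|_p\leq\|U\|_1^a\,\|U\|_q^{1-a}\lesssim\kappa^{a/12}\,T^{\alpha+a}.
\]
As $\alpha+a<\theta$, this is~\eqref{p3} with $\beta=a/12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{currents}]
Choose a Whitney covering of $\HH^*$ by discs $D_1(\lambda_l)$ such that the discs $D_{20}(\lambda_l)$ have bounded overlap. Choose a subordinate partition of unity $\pi_l\geq0$ whose derivatives are bounded in the local coordinates. A subscript $l$ marks quantities attached to $\lambda_l$. Set
\[
\Gamma(\lambda,\mu)=\frac{({\rm Im}\,\lambda\;{\rm Im}\,\mu)^2}{|\mu-\bar\lambda|^4},\qquad\Gamma_{ll'}=\Gamma(\lambda_l,\lambda_{l'}).
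\]
We claim that, for every $\beta>0$,
\beq\label{sum}
\sum_{l'}\Gamma_{ll'}\,\kappa_{l'}^\beta\,T_{l'}^\theta\lesssim T_l^\theta .
\eeq
There are $O(1)$ discs for each dyadic range of $\kappa_{l'}<1/2$, and $\Gamma_{ll'}T_{l'}^\theta$ varies by a bounded factor among all these discs. So the whole sum is bounded by a constant times
\[
\int_\HH\Gamma(\lambda,\mu)\,T(\mu)^\theta\,\frac{d^2\mu}{({\rm Im}\,\mu)^{2}},\qquad\lambda=\lambda_l .
\]
Since $|\mu-\bar\lambda|\geq y+{\rm Im}\,\mu$ and $|\lambda|\geq y$, we have $T(\mu)\lesssim T(\lambda)\,(|\mu-\bar\lambda|/y)^3$. The integral is therefore $O\bigl(T(\lambda)^\theta\int_1^\infty s^{3\theta-3}ds\bigr)$. This proves~\eqref{sum}, because $3\theta<2$.

Let $G(\lambda,\mu)=(d\coth d-1)/(2\pi)$, where now $d=\log(|\mu-\bar\lambda|/|\mu-\lambda|)$. By Lemma~\ref{means} and M\"obius invariance, $G$ is a Green function of $-\LL$ on $\HH$. It satisfies $0<G\lesssim(1+d)\,\Gamma$. Fix $\zeta\in D_1(\lambda_l)$, and let $\G$ be the Green potential of the probability measure with density $k_r(\cdot-\zeta)$ in the coordinate at $\lambda_l$. The bound on $G$ and interior elliptic estimates give, in the coordinate at $\lambda_{l'}$,
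\[
\|\pi_{l'}\G\|_{C^2}\leq C_r\bigl(1+\log(1/\kappa_l)\bigr)\,\Gamma_{ll'} .
\]
Almost surely,
\beq\label{green}
|u*k_r(\zeta)|=\Bigl|\int u\,\LL\G\Bigr|\leq\sum_{l'}\Bigl|\int u\,\LL(\pi_{l'}\G)\Bigr| .
\eeq
To justify this, fix a small $\delta>0$. The terms with $\kappa_{l'}>\delta$ can be summed under the integral, because $\EE|u|\lesssim t$ and by~\eqref{sum}. The remainder is $\int u\,\LL(\pi\G)$, where $\pi$ equals $1$ near $i$, is supported in $|\lambda-i|\lesssim\delta$, and has derivatives of size $O(\delta^{-1})$ and $O(\delta^{-2})$ in $\lambda$. Since $\int\Delta(\pi\G)=0$, Lemma~\ref{pole} shows that this remainder tends to $0$ in $L^1$ as $\delta\to0$.

Insert~\eqref{p3} into~\eqref{green}, integrate over $\zeta$, and use~\eqref{p2}. We obtain
\[
\int_{D_1(\lambda_l)}|u|\leq Cr^2I_l+Z_l\,(T_l/\kappa_l)^\theta+C_r\,\kappa_l^{-\theta}\sum_{l'}\Gamma_{ll'}\bigl(\eta\,\kappa_{l'}I_{l'}+Z_{ll'}\,\kappa_{l'}^\beta T_{l'}^\theta\bigr),
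\]
where $Z_l$ and $Z_{ll'}$ are bounded in $L^p$. Each $I_l$ is bounded by a constant times the sum of the left-hand sides over boundedly many neighboring discs. By~\eqref{sum}, the variables $v_l=I_l\,(\kappa_l/T_l)^\theta$ therefore satisfy
\[
v_l\leq\sum_{l'}\mathcal K_{ll'}\,v_{l'}+Z'_l,\qquad\sup_l\|Z_l'\|_p\leq C(p,\eta,r).
\]
Here $\mathcal K$ is deterministic and nonnegative, with row sums at most $Cr^2+C_r\eta$. Choose first $r$ and then $\eta$ so that these sums are at most $1/2$.

By Lemma~\ref{pole}, $\sup_l\EE\,v_l<\infty$. Hence each component of $\mathcal K^Nv$ tends to $0$ in $L^1$ as $N\to\infty$, and iteration gives $v\leq\sum_{N\geq0}\mathcal K^NZ'$ almost surely. Thus $\|I_l\|_p\lesssim(T_l/\kappa_l)^\theta$, uniformly in $t$. By covering, the same bound holds for $I$ at any $\lambda_0$. Now~\eqref{p1} proves the theorem for $n=0$, and translation invariance gives it for all $n$.
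\end{proof}

\section{Spin transfer and the dynamical exponent}\label{s4}

We now deduce Theorem~\ref{main} by looking at spectral parameters of size $\varepsilon:=t^{-1/3}$. Theorem~\ref{currents}, \eqref{gbound} and~\eqref{fB} imply
\beq\label{Mbound}
\bigl\|\log\|M_n(t,\lambda)\|\,\bigr\|_p\lesssim T(\lambda)/\kappa(\lambda).
\eeq

\begin{proof}[Proof of the upper bound in~\eqref{main1}]
The matrix $M_n(t,\lambda)$ is holomorphic for $|\lambda|<1$ and unitary for real $\lambda$. By~\eqref{lax}, it equals $1+\lambda\hat J_n(t)+O(\lambda^2)$. So $f=\log\|M_n\|$ is continuous and subharmonic, it vanishes on the real axis, and $f(iy)=y|J_n(t)|+O(y^2)$.

Consider the upper half-disc of radius $\varepsilon/2$. For small $y$, the harmonic measure of the point $iy$ has angular density $O(y/\varepsilon)$ on the arc. Hence
\[
|J_n(t)|\lesssim\varepsilon^{-1}\int_0^\pi f(\varepsilon e^{i\vartheta}/2)\,d\vartheta .
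\]
On this arc $T\leq2$ and $\kappa\geq1/3$. By~\eqref{Mbound}, $\|J_n(t)\|_p\lesssim t^{1/3}$.
\end{proof}

For the lower bounds, put
\[
v(\ell,t):=\EE\,|\Sigma_\ell(t)-\Sigma_\ell(0)|^2=\EE\,|J_\ell(t)-J_0(t)|^2 .
\]
We show that if the spins were frozen on the scale $t^{2/3}$, then the scaling limit of $\gamma$ would be harmonic.

\begin{lemma}\label{low}
There are $c,C,t_0>0$ such that for each $t\geq t_0$ some $\ell\leq Ct^{2/3}$ satisfies $v(\ell,t)\geq c\,t^{2/3}$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of times $t\to\infty$, and of equilibrium solutions, along which
\beq\label{frozen}
\max_{\ell\leq C/\varepsilon^2}\varepsilon^2\,v(\ell,t)\to0\qquad\text{for every }C .
\eeq
For $a\in\ZZ$ let $n_a=a\lfloor\varepsilon^{-2}\rfloor$. For $z\in\HH$ put $\lambda=\varepsilon z$ and $M^a(z)=M_{n_a}(t,\lambda)$. Let $\Phi^a_s(z)\in SL_2(\CC)$ be the transfer matrix from site $0$ to site $n_a$ at time $s$, built from the holomorphic factors $(1+\lambda^2)^{-1/2}L_n(s)$. By~\eqref{zc}, $M^a\Phi_0^a=\Phi_t^aM^0$. By Lemma~\ref{means} and~\eqref{gform},
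\[
\varepsilon^{-2}\gamma(\varepsilon z)\to\gamma_\infty(z):=\tfrac23({\rm Im}\,z)^2,\qquad tg(\varepsilon z)\to-\tfrac83\,{\rm Re}\,z\,({\rm Im}\,z)^2 .
\]

We first show that $\Phi^a_t(z)-\Phi^a_0(z)\to0$ in probability. Take $a>0$; the case $a<0$ is the same with the inverse factors. The scalar normalization converges to $e^{-az^2/2}$ and can be ignored. Split $\{1,\dots,n_a\}$ into $K$ nearly equal blocks, and replace the product of the $L_n$ over each block by $1+\lambda\sum\hat S_n$. Ordered products of the $\hat S_n$ over distinct sets of sites are orthonormal for the inner product $\frac12\EE\,\tr(\Phi^*\Phi')$. So the mean square error of the replacement tends to
\[
e^{a|z|^2}-(1+a|z|^2/K)^K ,
\]
which is small for large $K$. For fixed $K$ the block sums $\lambda\sum\hat S_n$ are tight, and by~\eqref{frozen} their values at times $0$ and $t$ differ by $o(1)$ in probability. This proves the claim.

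By \eqref{la2} and~\eqref{mom}, locally uniformly in $z$,
\beq\label{growth}
\bigl\|\log\|\Phi_s^a(z)\|-|n_a|\,\gamma(\varepsilon z)\bigr\|_2\lesssim1+|a|^{1/2}.
\eeq
Together with~\eqref{Mbound}, the submean inequality and Montel's theorem, this shows that $M^a$ and $\Phi^a_s$ are tight as holomorphic functions on compact subsets of $\HH$. Fix $z_0=1+i$. The projectors $R^a=R_{n_a}(0,\varepsilon z_0)$ are also tight. Pass to a joint limit in law along a subsequence, and keep the same notation. In the limit $\Phi_0^a=\Phi^a_t=:\Phi^a$, so
\[
M^a=\Phi^aM^0(\Phi^a)^{-1}.
\]
The laws of $M^a$ and of $R^a$ do not depend on $a$. The bound~\eqref{growth} holds with $|a|\gamma_\infty(z)$ in place of $|n_a|\gamma(\varepsilon z)$. Before the limit we had $\EE\log\|M_0\|\geq|\EE\,b|=t|g|$, so uniform integrability gives $\EE\log\|M^0(z_0)\|\geq8/3$.

We next show that $M^0(z_0)$ commutes with $R^0$. Evaluate all matrices at $z_0$, and let $\psi$ be a unit vector in the range of $R^0$. By~\eqref{mom}, $\log|\Phi^a\psi|=a\gamma_\infty+O(|a|^{1/2})$ in $L^2$. The matrix $R^0M^0(1-R^0)$ has the form $v\mapsto c\det(\psi,v)\psi$. Conjugation by $\Phi^a$ therefore gives
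\[
\|R^aM^a(1-R^a)\|=|c|\,|\Phi^a\psi|^2 .
\]
The left-hand side is tight as $a\to+\infty$, so $c=0$. In the same way, using~\eqref{la1} and letting $a\to-\infty$, we get $(1-R^0)M^0R^0=0$.

Thus $M^0(z_0)$ is almost surely diagonalizable. With positive probability it differs from $\pm1$, and then its eigenvalues are distinct. So there is a closed disc $D$ around $z_0$ such that, on an event of positive probability, $M^0$ has distinct eigenvalues throughout $D$.

On this event let $\Pi^0$ be a holomorphic rank-one spectral projector of $M^0$ on $D$, and let $\Pi^a=\Phi^a\Pi^0(\Phi^a)^{-1}$. Then $\Pi^a$ is an affine function of $M^a$ whose coefficients do not depend on $a$. Along a subsequence $a\to+\infty$, we therefore have, almost surely on the event,
\[
\sup_D\log\|\Pi^a\|=o(a),\qquad a^{-1}\log\|\Phi^a\|\to\gamma_\infty\quad\text{in }L^1(D).
\]
The functions
\[
\phi_a=a^{-1}\log\|\Phi^a\Pi^0\|,\qquad\phi'_a=a^{-1}\log\|\Phi^a(1-\Pi^0)\|
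\]
are subharmonic. By \eqref{la1}--\eqref{la2}, $\phi_a+\phi_a'\to0$ uniformly and $|\phi_a|\to\gamma_\infty$ in $L^1(D)$. An $L^1$-bounded family of subharmonic functions is relatively compact in $L^1_{\rm loc}$ \cite[Theorem~4.1.9]{Ho}. Any limit $\phi$ of the $\phi_a$ is both subharmonic and superharmonic, hence harmonic, and $|\phi|=\gamma_\infty$. By continuity $\phi=\pm\frac23({\rm Im}\,z)^2$, which is not harmonic. This contradiction proves the lemma.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Put $\Lambda=t^{2/3}$. The spins at each time are uncorrelated, so for finitely supported $(c_n)$,
\[
\EE\,\Bigl|\sum_nc_n\bigl(S_n(t)-S_n(0)\bigr)\Bigr|^2\leq4\sum_n|c_n|^2 .
\]
The stationary sequence $S_n(t)-S_n(0)$ therefore has a spectral density $F$, summed over the three components, with $0\leq F\leq4$. In terms of it,
\[
v(\ell,t)=\frac1{2\pi}\int_{-\pi}^\pi\frac{\sin^2(\ell\vartheta/2)}{\sin^2(\vartheta/2)}\,F(\vartheta)\,d\vartheta .
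\]
The range $|\vartheta|>K/\Lambda$ contributes $O(\Lambda/K)$, and the kernel is at most $\ell^2$. Taking the value of $\ell$ from Lemma~\ref{low}, we find constants $K\geq1$ and $c'>0$ such that
\[
\int_{|\vartheta|\leq K/\Lambda}F(\vartheta)\,d\vartheta\geq c'/\Lambda .
\]
Now let $\ell\geq\Lambda$ be arbitrary. The part of this interval on which $|\sin(\ell\vartheta/2)|\leq\eta$ has measure $O(\eta K/\Lambda)$. Since $F\leq4$, for a small constant $\eta$ the remaining part carries at least $c'/(2\Lambda)$ of the integral. There the kernel is at least $4\eta^2\Lambda^2/K^2$. Hence $v(\ell,t)\gtrsim\Lambda$.

On the other hand, $v(\ell,t)\leq4\,\EE|J_0(t)|^2\lesssim\Lambda$. The middle term of~\eqref{main2} equals $v(\ell,t)/(2\ell)$, so \eqref{main2} follows. We have also shown that $\EE|J_0(t)|^2\gtrsim t^{2/3}$. This gives the lower bound in~\eqref{main1} for $p\geq2$. For $p<2$ it follows from H\"older's inequality and the upper bound with $p=4$.
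\end{proof}

\begin{proof}[Proof of Corollary~\ref{scal}]
By~\eqref{chain}, $dH_n/dt=j_n$. Theorem~\ref{main}, stationarity and the independence of the spins give, for integer arguments and every $p$,
\[
\|H_n(t)-H_{n'}(t')\|_p\lesssim|n-n'|^{1/2}+|t-t'|^{1/3}.
\]
The same bound holds for the interpolation at all arguments, and it is invariant under the rescaling. Kolmogorov's criterion gives tightness, and Donsker's theorem identifies the spatial increments. The bounds~\eqref{main1} pass to the limit by uniform integrability.
\end{proof}

\end{document}
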